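\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Convex level sets in the plane]{Convex level sets in the plane \\ and a stress function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 35J61, 35B05, 35R35. Keywords: convexity, level sets, semilinear equations, uniqueness, plasma problem.}

\begin{abstract}
Let $f\ge 0$ have primitive $F$, with $F/f$ convex. We prove that every positive solution of the Dirichlet problem for $-\Delta u=f(u)$ on a smooth bounded convex plane domain has convex level sets, with no stability or minimality assumption. We deduce that the Morse index is at most one, and that the solution is unique if $f$ is superlinear. In particular, Temam's plasma problem on such a domain has a unique solution, and the plasma is convex.
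\end{abstract}

\maketitle

\section{Introduction}

Convex domains often pass their shape on to solutions of elliptic equations. For harmonic functions this is the theorem of Gabriel \cite{G} and Lewis \cite{Le}, and for the torsion function and the first eigenfunction it is due to Makar-Limanov \cite{ML} and Brascamp-Lieb \cite{BL}. Lions \cite{Li} suggested that positive solutions of $-\Delta u=f(u)$ vanishing on the boundary of a convex domain should have convex level sets in general. Some condition on $f$ is needed: there are plane counterexamples of Hamel-Nadirashvili-Sire \cite{HNS}, and stable ones of Zhang \cite{Z}.

The positive results come mainly from two methods. One applies the maximum principle to a function of two or more points \cite{ALL, Ke, Ko, RR}, an example being Weinkove's quantity $(Du(y)-Du(x))\cdot(y-x)$ for $x,y$ on a common level set \cite{W}. It requires a comparison principle. The other combines a constant rank theorem \cite{CF} with a deformation, and only reaches solutions which can be joined to a known one. Neither applies to an arbitrary solution of a superlinear equation. For $f(u)=u^p$, $p>1$, Lin \cite{Lin} treated least energy solutions in the plane, and Lee-V\'azquez \cite{LV} constructed a solution with convex level sets for subcritical $p$ in any dimension. Very recently, Bartolucci-Cosentino-Dutta-Thizy \cite{BCDT} proved that this equation has only one positive solution on any bounded convex plane domain, using the ground state of an auxiliary convex domain.

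One would like a condition on $f$ which makes the level sets of \emph{every} solution convex, stable or not. In this paper we give such a condition in the plane. We work with the Airy stress function $A$ of $u$, defined by
\begin{equation}\label{airy}
D^2A=\Big(\tfrac12|Du|^2+F(u)\Big)I-Du\otimes Du,\qquad F(t)=\int_0^tf .
\end{equation}
The point is that the surface $x\mapsto (DA(x),u(x))$ solves an elliptic equation which has a comparison principle, even when the equation for $u$ has none.

Here is the setting. Throughout, $\Omega\subset\R^2$ is a bounded convex domain with smooth boundary, $f:[0,\infty)\to[0,\infty)$ is locally Lipschitz, and $u\in C^2(\Ob)$ satisfies
\begin{equation}\label{eq}
\begin{split}
-\Delta u={}&f(u),\quad u>0\quad\textrm{in }\Omega,\\
u={}&0\quad\textrm{on }\partial\Omega .
\end{split}
\end{equation}
Put $a=\max\{t\ge0 \mid F(t)=0\}$ and $m=\max u$, so that $m>a$. Our condition is
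\begin{equation}\label{H}
f>0\ \textrm{ and }\ F/f\ \textrm{ is convex on }(a,\infty).
\end{equation}
It holds for $f(t)=(t-a)_+^p$ with $p\ge1$ and $a\ge0$, and for many nonlinearities with no scaling symmetry, such as the one with $F(t)=t^3e^{-1/t}$.

The main theorem is the following.

\begin{theorem}\label{main}
Assume \eqref{H} and let $u$ be any solution of \eqref{eq}. Then all the sets $\{u>t\}$ are convex, and $u$ has exactly one critical point, a nondegenerate maximum. Moreover $w=\int_m^u(2F)^{-1/2}$ is concave on $\{u>a\}$.
\end{theorem}

Condition \eqref{H} and the function $w$ appear in work of Borrelli-Mosconi-Squassina \cite{BMS}. They prove concavity in all dimensions under the further assumption that $\sqrt F$ is concave, which makes the problem sublinear. Theorem \ref{main} removes that assumption in the plane.

For the proof we join the graph of $u$ to our surface through the surfaces $(DA(x)+cx,u(x))$, $c\ge0$. These would be embedded if
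$$(DA(y)-DA(x))\cdot(y-x)+c|y-x|^2$$
were positive for distinct $x,y$ on a common level set of $u$. This is the function of \cite{W} with $A$ in place of $u$. We control an intrinsic two-point function instead, and find that each surface bounds an immersed solid. Where $f=0$, the construction amounts to Traizet's correspondence between harmonic functions and minimal surfaces \cite{Tr}, and $c$ is the L\'opez-Ros parameter \cite{LR}. The idea of running that deformation on surfaces with convex plane boundary is due to Ros \cite{R}.

We then use the same deformation at the level of the linearized equation.

\begin{theorem}\label{unique}
Assume \eqref{H}. For every solution $u$ of \eqref{eq}, the second Dirichlet eigenvalue of $-\Delta-f'(u)$ is positive. If in addition $f(t)/t$ is strictly increasing on $(a,\infty)$, then \eqref{eq} has at most one solution.
\end{theorem}

For $f(t)=t^p$ this is the theorem of \cite{BCDT}, restricted to smooth domains. A new case of interest is Temam's model \cite{T1} for the equilibrium of a confined plasma. Given $\lambda,I>0$, one seeks a function $v$ and a constant $\gamma$ with
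\begin{equation}\label{plasma}
-\Delta v=\lambda v_+\ \textrm{ in }\Omega,\qquad v=\gamma\ \textrm{ on }\partial\Omega,\qquad \lambda\int_\Omega v_+=I .
\end{equation}
The plasma is the set $\{v>0\}$. It has a free boundary exactly when $\lambda$ exceeds the first Dirichlet eigenvalue $\lambda_1(\Omega)$; otherwise the problem is linear. Uniqueness holds for $\lambda<\lambda_2(\Omega)$ \cite{P,T2}, and Schaeffer \cite{S} showed that it fails in general on non-convex domains. To our knowledge the following was open.

\begin{corollary}\label{cor}
For every $\lambda>\lambda_1(\Omega)$ and $I>0$, problem \eqref{plasma} has exactly one solution, and the plasma $\{v>0\}$ is convex.
\end{corollary}

Part of the argument needs only $f\ge0$, and shows that $\{u>a\}$ is always connected (Remark \ref{conn}). For solutions concentrating at points, results of this type go back to Grossi-Takahashi \cite{GT}.

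\section{Proof of Theorem \ref{main}}

We have $u\in W^{3,s}(\Omega)$ for all $s<\infty$, and $Du\neq0$ on $\partial\Omega$ by the Hopf lemma. We will use the Hartman-Wintner theorem \cite{HW}: if $h\in W^{2,s}_{\mathrm{loc}}(\Omega)$, $s>2$, satisfies $|\Delta h|\le C|h|$ and $h\not\equiv0$, then near each of its zeros $h$ is asymptotic, together with its gradient, to a nonzero homogeneous harmonic polynomial. Write
$$P=F(u)+\tfrac12|Du|^2,\qquad q=F(u)-\tfrac12|Du|^2 .$$
By \eqref{eq} the matrix $Du\otimes Du+qI$ is divergence free. Its cofactor matrix is therefore the derivative of a map $\Phi\in C^2(\Ob;\R^2)$, which is the gradient $DA$ in \eqref{airy}:
\begin{equation}\label{Phi}
D\Phi=PI-Du\otimes Du,\qquad \Delta\Phi=2f(u)Du .
\end{equation}
For $c\ge0$ define
$$\Phi_c(x)=\Phi(x)+cx,\qquad X_c=(\Phi_c,u),\qquad \mathcal N_c=(-Du,\,q+c).$$
We denote points of $\R^2\times\R$ by $(z,t)$. The matrix $D\Phi_c$ multiplies $Du$ by $q+c$, and vectors orthogonal to $Du$ by $P+c$. Hence if $P+c>0$, then $X_c$ is an immersion with normal $\mathcal N_c$, and \emph{$\Phi_c$ preserves the unit tangents of the level curves of $u$}. In particular, for every $c\ge0$, $\Phi_c$ maps $\partial\Omega$ diffeomorphically onto the boundary of a convex body $K_c$.

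A second vertical coordinate will be useful. Let $Z_c(t)=\int_0^t\sqrt{2(F+c)}$ and $Y_c=(\Phi_c,Z_c(u))$. Where $F(u)+c>0$, we find from \eqref{Phi} that $Y_c$ is a conformal immersion with metric $(P+c)^2|dx|^2$ and unit normal $N$, where
$$N=\frac{(-Z_c'Du,\ q+c)}{P+c},\qquad \Delta Y_c=-\frac{2f\,(P+c)}{Z_c'}\,N .$$
Let $H$ denote the sum of the principal curvatures, signed to be positive on a sphere with its outer normal. Then
\begin{equation}\label{mean}
H=\frac{2f}{Z_c'\,(P+c)}\ge0 .
\end{equation}

Suppose $P+c>0$ on $\Ob$. A \emph{filling} of $X_c$ is a compact connected topological $3$-manifold $W$, whose boundary is $\Ob$ glued to $K_c$ along $\partial\Omega$, together with a continuous locally injective map $\pi:W\to\R^3$ which equals $X_c$ on $\Ob$ and $z\mapsto(z,0)$ on $K_c$. In other words, the closed surface is embedded in the sense of Alexandrov. The map $\pi$ is open on the interior of $W$, so $t\circ\pi>0$ there. It follows that $\mathcal N_c$ points out of $W$ near $\partial\Omega$, and hence everywhere. We note a consequence.

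\smallskip
$(*)$ \emph{An upward vertical ray, starting inside $K_c$ or at a point of $\Ob$ with $q+c<0$, lifts to the interior of $W$ until it reaches a point of $\Ob$ with $q+c\ge0$.}
\smallskip

The first two lemmas do not use \eqref{H}.

\begin{lemma}\label{fill}
$X_c$ has a filling for every $c>0$. If $P>0$ on $\Ob$, then so does $X_0$.
\end{lemma}

\begin{proof}
For large $c$ the map $\Phi_c$ is a diffeomorphism onto $K_c$, and the region under the graph $X_c$ is a filling. Now let $c$ range over a compact interval in $(0,\infty)$, and suppose $X_c$ has a filling $(W,\pi)$. Use $(z,Z_c(t))$ as Euclidean coordinates, and let $d$ be the length metric induced on $W$ by $\pi$. We claim that
\begin{equation}\label{twopoint}
|x-y|\le L\,d(x,y)\qquad\textrm{for }x,y\in\Ob,
\end{equation}
with $L$ independent of $c$ and of the filling.

Granting this, extend the map $x\mapsto x$ from $\Ob$ to a $2L$-Lipschitz map $\xi:W\to\R^2$. Each point of $W$ has a neighborhood in which $d$ is at most twice the Euclidean distance. So $\pi+\eta(\xi,0)$ is locally injective for $|\eta|\le1/(10L)$. It equals $X_{c+\eta}$ on $\Ob$, and by degree it maps $K_c$ homeomorphically onto $K_{c+\eta}$. Thus it is a filling of $X_{c+\eta}$, and finitely many such steps cover the interval.

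We prove \eqref{twopoint}. The immersions $Y_c$ have no double points on $\partial\Omega$. By compactness there are $r,\delta>0$ such that
\begin{equation}\label{local}
d(x,y)\ge|Y_c(x)-Y_c(y)|\ge\delta|x-y|
\end{equation}
if $|x-y|\le2r$, or if one of $x,y$ is within $r$ of $\partial\Omega$. It remains to bound
$$\rho=\min\{d(x,y) \mid x,y\in\Ob,\ |x-y|\ge r\}$$
from below. If $\rho<\delta r$, then by \eqref{local} any minimizing pair has $|x-y|>2r$, and both points are at distance more than $r$ from $\partial\Omega$. If $\rho$ is below a further uniform constant, a shortest path from $x$ to $y$ cannot reach $K_c$. Nor can it meet $\Ob$ at an intermediate point, since that point would form a better pair with $x$ or with $y$. So the path is a straight segment through the interior of $W$, normal to the surface at both ends.

Write the two sheets near the ends as graphs $g_1>g_2$ over the plane orthogonal to the segment, with $W$ between them. Nearby parallel segments also lift to $W$, so $g_1-g_2\ge\rho$, with equality at one point. By \eqref{mean}, $g_1$ is a supersolution and $g_2$ a subsolution of the minimal surface equation. The strong maximum principle gives $g_1-g_2\equiv\rho$ locally. Hence the points belonging to minimizing pairs form a nonempty subset of $\Omega$ which is both compact and open. This is impossible, and \eqref{twopoint} follows.

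Now suppose $P>0$. Then $q=-P<0$ on $\{u\le a\}$, so we may fix $\ve>0$ with
\begin{equation}\label{down}
q+\ve<0\quad\textrm{on }\{u\le a+2\ve\}.
\end{equation}
For $0\le c\le\ve$ repeat the argument with $Z_c$ replaced by $\int_0^t\sqrt{2(F+c)+\omega}$, where $\omega(t)\ge0$ is smooth, positive on $[0,a]$, and zero for $t\ge a+\ve$. The constants in \eqref{local} are now uniform down to $c=0$. The outer normals at the ends of a minimizing segment are opposite, so by \eqref{down} one end has $u>a+2\ve$. For small $\rho$ both ends then lie in $\{u>a+\ve\}$, where \eqref{mean} is still valid.
\end{proof}

\begin{lemma}\label{nocrit}
$Du\ne0$ on $\{u\le a\}$. Consequently $P>0$ on $\Ob$.
\end{lemma}

\begin{proof}
Suppose $x_0$ is a critical point with $0<t_0=u(x_0)\le a$. Since $f(t_0)=0$, the Hartman-Wintner theorem applies to $u-t_0$, and $F(u)=O((u-t_0)^2)$. In complex notation, with $g=u_1+iu_2$, \eqref{Phi} reads $d\Phi=F\,dx-\frac12g^2d\bar x$. So for some $k\ge2$ and $\alpha\ne0$,
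\begin{equation}\label{branch}
g\sim\alpha\,(\overline{x-x_0})^{k-1},\qquad \Phi(x)-\Phi(x_0)\sim-\frac{\alpha^2}{4k-2}\,(\overline{x-x_0})^{2k-1},
\end{equation}
and $q<0$ on a punctured neighborhood of $x_0$. The same holds at each critical point on this level. Hence for a small $\eta>0$ we have $q<0$ on $U=\{|u-t_0|\le\eta\}$ except at finitely many critical points, and $\Phi$ is finite-to-one on $U$.

Choose $t_1\in(t_0,t_0+\eta)$ and a closed disk $D$ centered at $\Phi(x_0)$ which misses $\Phi(\{u=t_1\})$. Let $\Gamma\subset U\cap\{u<t_1\}$ be a circle around $x_0$, so small that $\Phi(\Gamma)$ lies inside $D$ and avoids the images of the critical points in $U$. For small $c>0$ the following hold: $D$ misses $\Phi_c(\{u=t_1\})$; the curve $\Phi_c(\Gamma)$ lies in $D$ and misses $\Phi_c(U\cap\{q+c\ge0\})$; and by \eqref{branch} it winds $1-2k$ times around $\Phi(x_0)$. In particular $\Phi_c(x)=\Phi_c(y)$ for two distinct points $x,y\in\Gamma$.

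Take a filling of $X_c$. By $(*)$, the vertical segments from the points of $\Gamma$ up to height $t_1$ lift to the interior of $W$. Their upper ends form a connected subset of $\pi^{-1}(D\times\{t_1\})$. The latter set is compact and misses $\partial W$, so it is a covering space of the disk, necessarily trivial. Thus the segments from $x$ and from $y$ end at the same point of $W$. Going down from that point, both $x$ and $y$ are the first boundary point met, a contradiction.
\end{proof}

\begin{remark}\label{conn}
By Lemma \ref{nocrit}, the set $\{u>a\}$ is diffeomorphic to a disk for any locally Lipschitz $f\ge0$. Thus on a convex domain the plasma is connected for every such current profile.
\end{remark}

From now on assume \eqref{H}, and let $(W,\pi)$ be a filling of $X_0$. Write $Z=Z_0$, $Y=Y_0$, and add a constant to $\Phi$ so that $0$ is interior to $K_0$. Define $G$ by
$$G(Z(t))=\sqrt{2F(t)}\ \frac{F(t)}{f(t)},\qquad t>a .$$
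The convex function $F/f$ tends to $0$ at $a$, because $f/F$ is not integrable there. Also $G'(Z(t))=\frac12+(F/f)'(t)$ almost everywhere. Therefore
\begin{equation}\label{G}
G\textrm{ is convex},\qquad G(0)=0,\qquad G'\ge\tfrac12 .
\end{equation}
Since $1+N_3=2F/P$, equation \eqref{mean} becomes $H=(1+N_3)/G(Z)$ on $\{u>a\}$.

We need a form of this equation which is valid across $t=a$. Let $S$ be an oriented $C^2$ surface whose normal at $(z,t)$ is a positive multiple of $\mathcal N=(-g,F(t)-\frac12|g|^2)$, where $g\in\R^2$ and $P:=F(t)+\frac12|g|^2>0$. The vector $g$ is unique. It is a $C^1$ function of $t$ and the unit normal, since $\det(\partial_{g_1}\mathcal N,\partial_{g_2}\mathcal N,\mathcal N)=P$. Parametrize $S$ by a map $X$ with $\partial_jX=(Pe_j-g_jg,\,g_j)$ at the given point, and set
$$\mathcal E(S)=-\mathcal N\cdot\Delta X-f(t)\Big(F(t)+\tfrac32|g|^2\Big).$$
On graphs, $\mathcal E$ is a quasilinear elliptic operator with locally Lipschitz coefficients. By \eqref{Phi}, the surface $X_0$ satisfies $\mathcal E=0$. For $t>a$ the chain rule gives
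\begin{equation}\label{E1}
\sqrt{2F}\ \mathcal E(S)=P^3\Big(H-\frac{1+N_3}{G(Z)}\Big),
\end{equation}
where $H$ and $N$ are those of $S$ in the coordinates $(z,Z)$. For $0<t\le a$, $S$ is a graph $t=v(z)$ with downward normal and $Dv\neq0$, and
\begin{equation}\label{E2}
\mathcal E(S)=P^3\Delta v .
\end{equation}

We compare $X_0$ with its own convex hull, taken level by level below height $a$. For $0\le t\le a$ let $C_t=\conv\Phi(\{u=t\})$. For $a\le t\le m$ let $C_t$ be the slice at height $Z(t)$ of the convex body $C=\conv Y(\{u\ge a\})$. The two definitions agree at $t=a$. Put
$$B=\{(z,t) \mid 0\le t\le m,\ z\in C_t\}.$$
On a horizontal slice of $W$, a linear function of $z$ attains its maximum on $\Ob$. Hence $\pi(W)\subset B$. With $(*)$ and \eqref{down} this gives
\begin{equation}\label{mono}
\Phi(\{u=s\})\subset C_{s'}\qquad\textrm{for }0\le s\le s'\le a+2\ve .
\end{equation}
For $0<\lambda\le1$ let $B_\lambda=\Theta_\lambda(B)$, where
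$$\Theta_\lambda(z,t)=\begin{cases}(\lambda z,\,t),&t\le a,\\ (\lambda z,\,Z^{-1}(\lambda Z(t))),&t>a.\end{cases}$$

\begin{lemma}\label{sub}
Suppose a $C^2$ surface $S$ passes through a point $(z,t)\in B_\lambda$ with $t>0$, and near this point $B_\lambda$ lies on the side of $S$ opposite to the normal. Then $\mathcal E(S)\le0$ at $(z,t)$.
\end{lemma}

\begin{proof}
First let $t>a$. We argue as for convex envelopes \cite{ALL}, in the coordinates $(z,Z)$. Our point is $\lambda\sum\theta_iY(x_i)$ with $\theta_i>0$, $\sum\theta_i=1$ and $u(x_i)\ge a$. The normal $N$ of $S$ is an outer normal of $C$ at each $Y(x_i)$, and $N\ne-e_3$.

We check that $u(x_i)>a$. This is clear if $N=e_3$. Otherwise, if $u(x_i)=a$, the inclusion $\pi(W)\subset B$ shows that $-Du(x_i)$ is a positive multiple of the horizontal part of $N$. Then the derivative of $Y$ along $Du$, which is $(-\frac12|Du|^2Du,0)$, points out of $C$. This is impossible.

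So at each $Y(x_i)$ we have a $C^2$ sheet in $C$, with normal $N$ and mean curvature $(1+N_3)/G_i$, where $G_i=G(Z(u(x_i)))$. Write it as a graph $h\mapsto Y_i(h)$ over $N^\perp$. The surface $h\mapsto\lambda\sum\theta_iY_i(G_ih)$ lies in $\lambda C$, and so touches $S$ from inside. With $\bar G=\lambda\sum\theta_iG_i$, comparison of the mean curvatures gives
$$\bar G^2H\le\lambda\sum\theta_iG_i^2\,\frac{1+N_3}{G_i}=\bar G\,(1+N_3).$$
By \eqref{G} we have $G(Z(t))\le\bar G$. Now \eqref{E1} yields $\mathcal E(S)\le0$.

Next let $0<t\le a$. By \eqref{mono}, $B_\lambda$ contains $\lambda\conv\Phi(\{u=s\})\times\{s'\}$ for all $s\le s'$ close to $t$. Since $(z,t)$ is not interior to $B_\lambda$, the point $z$ is on the boundary of $\lambda C_t$, with outer unit normal $e$, say. Write $z=\lambda\sum\theta_iz_i$ with $z_i\in\Phi(\{u=t\})$ on the corresponding support line. A sheet of $X_0$ through $(z_i,t)$ is the graph of a function $v_i$, with $W$ above it. As $\pi(W)\subset B$, we have $Dv_i(z_i)=\rho_ie$ with $\rho_i>0$. Also $\Delta v_i(z_i)=0$ by \eqref{E2}.

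We now move the $z_i$ so that they stay on a common level, as in \cite{G,RR,W}. The implicit function theorem gives $C^2$ functions $\alpha_i$ near $0\in\R^2$ such that
$$z_i(h)=z_i+h/\rho_i+\alpha_i(h)e\quad\textrm{satisfies}\quad v_i(z_i(h))=t+e\cdot h .$$
Differentiating, we see that $\alpha_i$, $D\alpha_i$ and $\Delta\alpha_i$ vanish at $0$. The surface $h\mapsto(\lambda\sum\theta_iz_i(h),\,t+e\cdot h)$ lies in $B_\lambda$, as do the points just above it. Hence $S$ is the graph of a function $v$ with $Dv\ne0$, oriented downward, and
$$v\Big(\lambda\sum\theta_iz_i(h)\Big)\le t+e\cdot h,$$
with equality at $h=0$. Taking the Laplacian in $h$ at $0$ gives $\Delta v(z)\le0$.
\end{proof}

We now inflate $B_\lambda$ inside $W$. By a lift we mean a continuous map $s_\lambda:B\to W$ with $\pi\circ s_\lambda=\Theta_\lambda$. It is unique if it exists, since it is determined at height $0$. For small $\lambda$ the set $B_\lambda$ lies in $\operatorname{int}K_0\times[0,a+2\ve]$, so by $(*)$ there is a lift whose image misses $\Ob$. This property is open in $\lambda$, because $\pi$ is a local homeomorphism from $W\setminus\Ob$ to the half-space $\{t\ge0\}$. Let $\lambda_*\le1$ be the largest number such that it holds for all $\lambda<\lambda_*$. Since $W$ is compact and $\pi$ is locally injective, the lifts converge uniformly to a lift $s_{\lambda_*}$.

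Suppose $\lambda_*<1$. Then $\mathcal C=s_{\lambda_*}(B)\cap\Ob$ is nonempty and compact. It misses $\partial\Omega$, since $\lambda_*K_0$ is interior to $K_0$. Near a point of $\mathcal C$, the closed set $B_{\lambda_*}$ lies on the inner side of a $C^2$ solution of $\mathcal E=0$ and touches it. By Lemma \ref{sub} this set is a subsolution in the viscosity sense. The strong maximum principle applies, as Hopf's barrier argument uses only $C^2$ test surfaces. So $B_{\lambda_*}$ contains a neighborhood of the contact point in the sheet. Thus $\mathcal C$ is open in $\Omega$, a contradiction.

Hence $\lambda_*=1$. As $\pi(W)\subset B$, the map $s_1$ takes boundary to boundary, and by invariance of domain it takes interior to interior. Its image therefore meets the interior of $W$ in an open and closed set. We conclude that \emph{$\pi$ is a homeomorphism of $W$ onto $B$}.

In particular $Y(\{u>a\})\subset\partial C$. At a critical point of $u$ we have $u>a$ and $N=e_3$, so $u=m$. For $0\le t<m$, the map $\Phi$ takes the regular curve $\{u=t\}$ diffeomorphically onto $\partial C_t$ and preserves its unit tangent. Therefore $\{u>t\}$ is convex. On $\{u>a\}$ we have
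$$N=\frac{(-2Dw,\ 1-|Dw|^2)}{1+|Dw|^2},\qquad \Delta w=-\frac{f}{\sqrt{2F}}\,(1+|Dw|^2)<0 .$$
So $\det D^2w$ is a positive multiple of the Gauss curvature of $\partial C$, and $w$ is concave.

Finally, suppose $D^2u$ is degenerate at a maximum point, with $e_1$ in its kernel, say. Then $u_1$ is asymptotic there to a homogeneous harmonic polynomial $h$ of degree $k\ge2$. Since the sets $\{u>t\}$ are convex, $u_1$ never passes from negative to positive as $x_1$ increases, and neither does $h$. But $h(\cdot,1)$ has at least $k-1$ simple real zeros. This forces $h$ to be a multiple of $x_1x_2$, which passes from negative to positive on one of the lines $x_2=\pm1$. So every maximum point is nondegenerate. The set of these points is convex, hence a single point. This completes the proof of Theorem \ref{main}.

\section{From Convexity to Uniqueness}

We keep the notation above. Since $u$ has only one critical point, $f'(u)$ is defined almost everywhere and is bounded. Put $J=\det D^2u$ and $E=Du\cdot DP$. From $DP=-(\cof D^2u)Du$ we obtain
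\begin{equation}\label{ids}
D^2u\,DP=-J\,Du,\qquad \Delta P=-2J,\qquad |DP|^2=fE-J|Du|^2 .
\end{equation}
For $0\le\tau\le1$ define
$$\ell_\tau=1-\tau+\tau P,\qquad V_\tau=f'(u)-\frac{4\tau J}{\ell_\tau}-\frac{2\tau^2|DP|^2}{\ell_\tau^2},\qquad L_\tau=\Delta+V_\tau .$$
Thus $L_0$ is the linearization of \eqref{eq}, and $\tau$ plays the role of $1/(1+c)$. By \eqref{ids},
\begin{equation}\label{M}
M_\tau\chi:=\ell_\tau L_\tau(\chi/\ell_\tau)=\Delta\chi+f'(u)\chi-\frac{2\tau}{\ell_\tau}\big(DP\cdot D\chi+J\chi\big).
\end{equation}
In particular $L_\tau(u_i/\ell_\tau)=0$ for $i=1,2$. Let $\mu_1(\tau)<\mu_2(\tau)\le\cdots$ be the Dirichlet eigenvalues of $-L_\tau$. They are continuous in $\tau$.

\begin{lemma}\label{stable}
$\mu_1(1)>0$.
\end{lemma}

\begin{proof}
We use the infinitesimal form of the dilations $\Theta_\lambda$. Let $\zeta=Z/Z'$ for $t>a$ and $\zeta=0$ for $t\le a$. For $t>a$ we have $0<\zeta\le t-a$ and $\zeta'=1-Z/(2G(Z))$, which is nonnegative and nondecreasing by \eqref{G}. So $\zeta$ is convex and Lipschitz, and
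\begin{equation}\label{zeta}
2F\zeta'+f\zeta=2F,\qquad 2F\zeta''+3f\zeta'+f'\zeta=2f .
\end{equation}
Set $\chi=-\Phi\cdot Du+\zeta(u)q$. Where $u\le a$, $\chi$ is positive because $-Du$ is an outer normal of $C_u\supset K_0$ at $\Phi$. Where $u>a$, we have $Z'\chi=P\,Y\cdot N$, and the support function of $C$ is positive in all directions other than $-e_3$. Hence $\chi>0$ on $\Ob$.

Using \eqref{Phi}, \eqref{ids} and $q=2F-P$, compute
\[
\begin{split}
M_1(-\Phi\cdot Du)={}&2f\,(P-2|Du|^2)+4FE/P,\\
M_1q={}&f'\,(P+|Du|^2)-2f^2-2fE/P,\\
M_1(\zeta q)={}&\zeta M_1q+\zeta'\big(f\,(4|Du|^2-q)-4FE/P\big)+\zeta''q|Du|^2 .
\end{split}
\]
Adding and using \eqref{zeta}, we get $M_1\chi=-2P^2\zeta''(u)\le0$. This holds in the sense of distributions: $\zeta'$ is locally Lipschitz away from $a$, and a jump at $a$ contributes a nonpositive measure on the regular curve $\{u=a\}$, where $q<0$.

So $\phi_*=\chi/P$ is a Lipschitz supersolution of $L_1$, positive on $\Ob$. Testing with $\phi^2/\phi_*$ gives, for nonzero $\phi\in H^1_0(\Omega)$,
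$$\int_\Omega|D\phi|^2-V_1\phi^2\ \ge\ \int_\Omega\phi_*^2\,|D(\phi/\phi_*)|^2>0 .\qedhere$$
\end{proof}

Next we show that at most one eigenvalue can reach zero as $\tau$ goes from $1$ to $0$. The reason is that the crossings are governed by the mixed area of plane curves, a form with only one positive direction.

Suppose $L_\tau\phi=0$ with $\phi=0$ on $\partial\Omega$, and put $\chi=\ell_\tau\phi$. Since $u_i/\ell_\tau$ solves the same equation, the matrix $\ell_\tau^{-2}(\chi u_{ij}-u_i\chi_j)$ is divergence free in $j$. Taking cofactors, we find $\beta\in W^{2,s}(\Omega;\R^2)$ with
\begin{equation}\label{beta}
\partial_j\beta_i=\ell_\tau^{-2}\big(\chi\,(\cof D^2u)_{ij}-(Du\cdot D\chi)\,\delta_{ij}+\chi_iu_j\big).
\end{equation}
Let $\nu$ and $T$ be the outer unit normal and the positive unit tangent of $\partial\Omega$. Then
\begin{equation}\label{tang}
\partial_T\beta=\ell_\tau^{-1}|Du|\,(\partial_\nu\phi)\,T\quad\textrm{on }\partial\Omega .
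\end{equation}
For $\sigma,\tau\in[0,1]$ we have $V_\tau-V_\sigma=(\sigma-\tau)R_{\sigma\tau}$, where
$$R_{\sigma\tau}=\frac1{\ell_\sigma\ell_\tau}\Big(4J+2|DP|^2\Big(\frac\sigma{\ell_\sigma}+\frac\tau{\ell_\tau}\Big)\Big).$$

\begin{lemma}\label{area}
Let $\phi$ and $\tilde\phi$ lie in the Dirichlet kernels of $L_\tau$ and $L_\sigma$, with associated maps $\beta$ and $\tilde\beta$. Then
$$\mathcal A(\beta,\tilde\beta):=\int_{\partial\Omega}\det(\beta,d\tilde\beta)=\int_\Omega R_{\sigma\tau}\,\phi\,\tilde\phi .$$
If $\sigma\neq\tau$, both sides vanish.
\end{lemma}

\begin{proof}
Let $b=\beta\cdot Du$. By \eqref{beta}, $Db=D^2u\,\beta-\ell_\tau^{-2}\chi\,DP$. With \eqref{ids} this gives
$$DP\cdot Db+Jb=-\frac\phi{\ell_\tau}|DP|^2,\qquad \Delta b+f'(u)b=\frac\phi{\ell_\tau}\Big(4J+\frac{2\tau}{\ell_\tau}|DP|^2\Big).$$
Hence $L_\sigma(b/\ell_\sigma)=R_{\sigma\tau}\phi$ by \eqref{M}. Multiply by $\tilde\phi$ and integrate by parts:
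$$\int_\Omega R_{\sigma\tau}\,\phi\,\tilde\phi=\int_{\partial\Omega}(\beta\cdot\nu)\,\ell_\sigma^{-1}|Du|\,\partial_\nu\tilde\phi .$$
By \eqref{tang} the right side is $\mathcal A(\beta,\tilde\beta)$. The last assertion follows from Green's identity $\int_\Omega(V_\tau-V_\sigma)\phi\tilde\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Assume for a contradiction that $\mu_2(0)\le0$. By Lemma \ref{stable}, $\mu_2$ has a largest zero $\tau<1$, and $\mu_1$ has a zero $\sigma\in(\tau,1)$.

Take $\tau_k\downarrow\tau$ such that normalized second eigenfunctions $\phi_k$ of $-L_{\tau_k}$ converge to an element $\phi\neq0$ of the kernel of $L_\tau$. We have $\mu_2(\tau_k)>0$ and
$$\mu_2(\tau_k)\int_\Omega\phi\,\phi_k=(\tau_k-\tau)\int_\Omega R_{\tau_k\tau}\,\phi\,\phi_k .$$
Letting $k\to\infty$, Lemma \ref{area} gives $\mathcal A(\beta,\beta)\ge0$. Let $\tilde\phi$ be a first eigenfunction of $-L_\sigma$. By the Hopf lemma and \eqref{tang}, $\tilde\beta(\partial\Omega)$ is a positively oriented convex curve, so $\mathcal A(\tilde\beta,\tilde\beta)>0$. The form $\mathcal A$ is symmetric, and $\mathcal A(\beta,\tilde\beta)=0$.

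Let $\vartheta$ be the angle of $\nu$. Choose $(c_1,c_2)\ne0$ so that $\hat\beta=c_1\tilde\beta+c_2\beta$ and $h=\hat\beta\cdot\nu$ satisfy $\int h\,d\vartheta=0$. By \eqref{tang}, $dh=(\hat\beta\cdot T)\,d\vartheta$. So $h$ is a Lipschitz function of $\vartheta$, and integration by parts and Wirtinger's inequality give
$$c_1^2\,\mathcal A(\tilde\beta,\tilde\beta)+c_2^2\,\mathcal A(\beta,\beta)=\mathcal A(\hat\beta,\hat\beta)=\int_0^{2\pi}(h^2-h_\vartheta^2)\,d\vartheta\le0 .$$
Therefore $c_1=0$, and $h$ is a linear combination of $\cos\vartheta$ and $\sin\vartheta$. On an arc of $\partial\Omega$ with positive curvature, $\beta$ is then constant, so $\partial_\nu\phi=0$ there. Unique continuation gives $\phi\equiv0$, a contradiction. Thus $\mu_2(0)>0$.

The rest is a standard degree count. Suppose $f(t)/t$ is strictly increasing on $(a,\infty)$ and that there are two distinct solutions, both less than a constant $t_1$. We have $F/f<t/2$ on $(a,\infty)$, so the slopes of the convex function $F/f$ are at most $1/2$. For $t\ge t_1$ replace $f$ by $\kappa(t-t_0)$, where
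$$t_0=t_1-\frac{2F(t_1)}{f(t_1)}>0,\qquad \kappa=\frac{f(t_1)}{t_1-t_0}.$$
Then $F/f=(t-t_0)/2$ for $t\ge t_1$, so both hypotheses are preserved. Note that $f(0)=0$, and set $f=0$ for $t<0$. Testing \eqref{eq} with the first eigenfunction of $\Omega$ shows that
\begin{equation}\label{slopes}
\lim_{t\downarrow0}f(t)/t<\lambda_1(\Omega)<\kappa .
\end{equation}

The fixed points of the compact map $\mathcal T(u)=(-\Delta)^{-1}f(u)$ on $C(\Ob)$ are $0$ and the solutions of \eqref{eq}. By \eqref{slopes}, $s\mathcal T$ has no small nonzero fixed point for $0\le s\le1$, so $0$ has index $1$. Next consider
$$-\Delta u=(1-s)f(u)+s(\kappa u_++1),\qquad u|_{\partial\Omega}=0,\qquad 0\le s\le1 .$$
Its solutions are uniformly bounded, since otherwise normalizing them would produce a nonnegative Dirichlet eigenfunction with eigenvalue $\kappa$. There are none for $s=1$. So $\mathrm{Id}-\mathcal T$ has degree $0$ on large balls.

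At a solution $u$ of \eqref{eq}, $f$ is differentiable at $u(x)$ for almost every $x$. By dominated convergence $\mathcal T$ is Fr\'echet differentiable at $u$. Moreover
$$\int_\Omega|Du|^2-f'(u)u^2=\int_\Omega u\,\big(f(u)-uf'(u)\big)<0,$$
so $\mu_1(0)<0<\mu_2(0)$. Thus each solution is isolated and has index $-1$. The indices sum to zero, so there is exactly one solution, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\gamma\ge0$, then $v\ge0$, and testing \eqref{plasma} with the first eigenfunction gives $\lambda\le\lambda_1(\Omega)$. So $\gamma<0$, and $u=1+v/|\gamma|$ solves \eqref{eq} with $f(t)=\lambda(t-1)_+$. This $f$ satisfies \eqref{slopes} with $\kappa=\lambda$, so the degree count above gives exactly one such $u$. The value of $I$ then determines $\gamma$. The plasma is $\{u>1\}$, which is convex by Theorem \ref{main}.
\end{proof}

\begin{remark}
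Theorem \ref{main} and the first part of Theorem \ref{unique} use \eqref{H} only on the range of $u$, so they also apply to $f(t)=\lambda t^2(1-t)_+$, for example. The nonlinearities $e^t$ and $t^p-t$ are not covered. The existence of $\Phi$ is special to two dimensions, and we do not know whether the theorems hold for convex domains in $\R^n$, $n\ge3$.
\end{remark}

\end{document}
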